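# Alternating groups acting on manifolds of nonnegative Ricci curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** The alternating group $A_n$ acts on the round sphere of dimension $n-2$. Can it act on a manifold of nonnegative Ricci curvature of much smaller dimension?

We show that it cannot. If a finite group of isometries of a closed $N$-manifold with $\operatorname{Ric}\ge0$ has $A_n$ as a subquotient, then $N\ge(1-o(1))n$. The proof uses the heat kernel to measure how many sheets of a branched cover can be told apart at a given scale. Along the way, we prove a concentration inequality for this quantity, with a constant independent of the dimension.

## 1. Introduction

Suppose $M$ is a closed connected Riemannian manifold of dimension $N$, and $\Gamma$ is a finite group of isometries of $M$. Without further hypotheses $\Gamma$ is arbitrary, as every finite group acts on a hyperbolic surface. If $M$ is a round sphere, then $\Gamma$ is linear, and is controlled by Jordan's theorem. The extremal groups for Jordan's theorem in large dimension are symmetric groups [Co]. We ask: *how much of this survives if we assume only that the Ricci curvature is nonnegative?*

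**1.1. Main question.** *Let $N(n)$ be the least dimension of a closed connected manifold with $\operatorname{Ric}\ge0$ admitting a finite group of isometries with $A_n$ as a subquotient. How does $N(n)$ grow?*

We show that spheres are asymptotically optimal.

**1.2. Theorem. —** *For every $\varepsilon>0$ and all sufficiently large $n$,*
$$(1-\varepsilon)n\le N(n)\le n-2.$$

**1.3. Corollary. —** *Fix $\varepsilon>0$, and suppose $n$ is sufficiently large.*

*(a) If $M$ is a closed $N$-manifold with $\operatorname{Ric}\ge0$, and a finite quotient of $\pi_1(M)$ has $A_n$ as a subquotient, then $n\le(1+\varepsilon)N$.*

*(b) If $A_n$ acts faithfully and holomorphically on a connected compact Kähler manifold of complex dimension $k$ with $c_1=0$, then $n\le(2+\varepsilon)k$.*

For (a), pass to the corresponding finite cover. For (b), use Yau's unique Ricci-flat metric in an invariant Kähler class.

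**1.4. History.** For nonnegative *sectional* curvature, one can bound $n$ by combining Gromov's bound on Betti numbers [Gr] with the Mann–Su bound on elementary abelian groups [MS]. This fails for Ricci curvature, where Betti numbers are unbounded [SY]. There the main tools are the Margulis lemma of Kapovitch–Wilking [KW] and the structure theorem for approximate groups of Breuillard–Green–Tao [BGT]. The latter, together with the Bishop–Gromov inequality, shows that $N(n)\to\infty$, but gives no rate. We know of no published linear lower bound for $N(n)$. The parallel question for Fano varieties is studied by Esser–Ji–Moraga [EJM].

**1.5. Strategy.** We may work with $S_n$ in place of $A_n$. Consider the tower of branched covers $M/S_{j-1}\to M/S_j$. In §3 we attach to each cover its *information* at time $t$, which should be thought of as the logarithm of the number of sheets distinguishable at scale $\sqrt t$. In §4 we show that the whole tower has information at most $\frac N2\log\frac1t+O(n)$.

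In §§5–7 we show that the $n$ covers contribute at least about $\frac12\log\frac1t$ each, on average. In other words, the number of distinguishable sheets grows at least linearly with the frequency. This is an analytic counterpart of the linear growth of powers of a subspace in a primitive field extension, which follows from the Kneser theorem of Hou–Leung–Xiang [HLX].

**1.6. What remains.** Our argument gives no explicit error term, and does not decide whether $N(n)=n-2$ for large $n$. We also do not know whether the constant $2$ in Corollary 1.3(b) can be replaced by $1$.

**1.7. Conventions.** From §3 on, $M$ is closed and connected, of dimension $N$, with $\operatorname{Ric}\ge0$. We fix a finite group of isometries with a surjection onto $S_n$, and call the kernel $\Gamma_0$. All functions on $M$ are $\Gamma_0$-invariant, so $S_n$ acts on them. (Little is lost by taking $\Gamma_0=1$.)

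Volume is normalized to be a probability measure. We write $\bar f=\int f$, and $\|\cdot\|$ is the $L^2$ norm. Let $P_t=e^{t\Delta}$, and let $p_t(z,y)$ be the heat kernel averaged over $\Gamma_0$. It defines probability measures
$$\mu_t^z=p_t(z,y)\,dy\ \text{ on }M,\qquad \mathbb P_t=p_t(z,y)\,dz\,dy\ \text{ on }M\times M.$$

We use the following standard facts.

* **(H1)** [BGL, Thm. 4.7.2] $\ |\nabla P_tf|^2(z)\le\frac1{2t}\operatorname{Var}_{\mu_t^z}f\le P_t|\nabla f|^2(z)$.
* **(H2)** [BGL, §§5.4–5.5], [Da, §3.2] If $f$ is $L$-Lipschitz, then $\mu_t^z\{f-P_tf(z)\ge\varepsilon\}$ and $\mathbb P_t\{f(y)-f(z)\ge\varepsilon\}$ are both at most $e^{-\varepsilon^2/(4L^2t)}$.
* **(H3)** [LY] A positive solution $(u_t)_{t>0}$ of the heat equation with $\int u_t=1$ satisfies $\int|\nabla u_t|^2/u_t\le N/(2t)$ and $u_{t/2}(y)\le2^{N/2}e^{d(z,y)^2/(2t)}u_t(z)$. By Laplacian comparison, $\int d(\Gamma_0z,y)^2\,d\mu_t^z\le2Nt$.
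* **(H4)** By Bochner's formula, $\|\nabla^2f\|\le\|\Delta f\|$.
* **(H5)** By the spectral theorem, $\|f-P_tf\|\le\sqrt t\,\|\nabla f\|$, $\ \|\nabla P_tf\|\le\|f\|/\sqrt t$, and $\|\Delta P_tf\|\le\|f\|/t$.

## 2. Warm-up: Spheres and tori

**2.1. The upper bound.** The group $S_n$ acts faithfully on the unit sphere of the hyperplane $\sum x_i=0$ in $\mathbb R^n$. Hence $N(n)\le n-2$ for $n\ge3$.

**2.2. The picture to keep in mind.** This paragraph is only motivation. Let $S_n$ permute the coordinates of $(\mathbb R/\mathbb Z)^n$. A point is a configuration of $n$ labeled particles on a circle. Let them diffuse for a small time $t$, with $n$ very large, and erase the labels. Each label can be recovered only up to a proportion of about $\sqrt t$ of the particles. The information is thus about $\frac12\log\frac1t$ per particle, and adding up recovers the dimension.

On a general $M$ there are no coordinates. Most of our work goes into constructing substitutes for them.

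## 3. The information of a cover is concentrated

**3.1.** For $H\subset S_n$, let $p_t^H(z,y)=|H|^{-1}\sum_{h\in H}p_t(z,hy)$. This is symmetric in $z$ and $y$, and $H$-invariant in each variable. For subgroups $K\subset H$, define
$$\ell_{K,H}=\log\frac{p_t^K}{p_t^H},\qquad I_{K,H}(t,z)=\int\ell_{K,H}(z,y)\,d\mu_t^z(y),\qquad q_{K,H}=-\partial_tI_{K,H}.$$
We call $I_{K,H}$ the **information** of $M/K\to M/H$, and omit subscripts when they are clear.

A $K$-invariant function has the same integral against $p_t$ as against $p_t^K$. Thus $I$ is the relative entropy of $p_t^K(z,\cdot)$ with respect to $p_t^H(z,\cdot)$, and $0\le I\le\log[H:K]$. All of $\ell$, $I$, $q$ are additive in towers of subgroups.

**3.2. Lemma. —**

*(a) $q=\int|\nabla_y\ell|^2\,d\mu_t^z$, and $q_{1,H}\le N/(2t)$.*

*(b) $\int\nabla_z\ell\,d\mu_t^z=0$, and $|\nabla I|^2\le q$.*

*(c) If $K'$ commutes elementwise with $H$, then $I_{KK',HK'}\le I_{K,H}$.*

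*(d) If $F$ is $K$-invariant and $\sum_{h\in H}F\circ h=0$, then $|P_tF|^2\le2\|F\|_\infty^2\,I$.*

*Proof.* (a) Two positive solutions of the heat equation satisfy
$$\partial_t\int u\log(u/v)=-\int u\,|\nabla\log(u/v)|^2.$$
This is the first statement. For the second, differentiate $I_{1,H}=\int p_t\log p_t-\int p_t^H\log p_t^H$ and use (H3).

(b) Since $\nabla_z\log p_t^H$ is $H$-invariant in $y$, its integral against $\mu_t^z$ is $\int\nabla_zp_t^H\,dy=0$. The same holds for $K$. Hence $\nabla I(z)=(\nabla P_tf)(z)$, where $f=\ell(z,\cdot)$ is held fixed. Now apply (H1).

(c) Averaging both densities over $K'$ cannot increase their relative entropy.

(d) We have $P_tF=\int(p_t^K-p_t^H)F\,dy$. Apply Pinsker's inequality. ∎

It matters that the constant in the next statement does not depend on $N$ or on the spectral gap.

**3.3. Theorem. —** *For all $K\subset H$ and $t>0$, we have $\operatorname{Var}_{\mathbb P_t}\ell\le45\,t\,\bar q$.*

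We test against the solution of a Poisson equation, as in the almost-Schur lemma of De Lellis–Topping [DT]. The interpolation in time follows the commutator estimate of Ambrosio–Trevisan [AT].

*Proof.* Let $u=I-\bar I$. By (H1),
$$\operatorname{Var}\ell\le\|u\|^2+2t\bar q,$$
so we must bound $\|u\|$. Put $h=P_tu$, solve $\Delta\varphi=h$, and let $V=\nabla\varphi$. By (H4) and (H5), $\|\nabla^2\varphi\|\le\|u\|$ and $\|\nabla h\|\le\|u\|/\sqrt t$.

For a smooth function $W$ on $M\times M$, define
$$\Psi(W)=\int V\cdot(\nabla_1W-\nabla_2W)(w,w)\,dw.$$
We claim that
$$\Psi\big((\Delta_1-\Delta_2)W\big)=4\int\langle\nabla^2\varphi,\nabla_1\nabla_2W\rangle+\int\nabla h\cdot(\nabla_1W+\nabla_2W),\tag{1}$$
where the integrals are along the diagonal. By linearity and density we may take $W=f\otimes g$. One integration by parts turns the left side into
$$-2\int(\Delta f\,Vg+\Delta g\,Vf)-\int h\,(g\Delta f+f\Delta g).$$
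Another gives
$$\int(\Delta f\,Vg+\Delta g\,Vf)=-2\int\nabla^2\varphi(\nabla f,\nabla g)+\int h\,\nabla f\cdot\nabla g.$$
So the left side equals $4\int\nabla^2\varphi(\nabla f,\nabla g)-\int h\,\Delta(fg)$, which proves (1).

Now let $W_s=(P_s\otimes P_{t-s})\ell$ for $0\le s\le t$, so $\partial_sW_s=(\Delta_1-\Delta_2)W_s$. Along the diagonal, Lemma 3.2(b) and the symmetry of $\ell$ give $\nabla_2W_t=0$ and $\nabla_1W_t=\nabla I$. For $W_0$ the roles are reversed. Hence
$$\Psi(W_t)-\Psi(W_0)=2\int V\cdot\nabla I=-2\langle P_tu,u\rangle.\tag{2}$$

To estimate (1), note that the average over $w$ of $\nu_w=\mu_s^w\otimes\mu_{t-s}^w$ is $\mathbb P_t$. By (H1), $\nabla_1W_s$ and $\nabla_2W_s$ therefore each have norm at most $\sqrt{\bar q}$ on the diagonal.

Also by (H1), the map $f\mapsto\nabla P_sf(w)$ on $L^2(\mu_s^w)$ kills constants and has norm at most $(2s)^{-1/2}$. Taking the tensor product of two such maps, we get, in the Hilbert–Schmidt norm,
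$$|\nabla_1\nabla_2W_s|^2(w,w)\le\frac{\operatorname{Var}_{\nu_w}\ell}{4s(t-s)}.$$
The second inequality of (H1), applied in each variable, gives $\int\operatorname{Var}_{\nu_w}\ell\,dw\le2t\bar q$.

Integrate (1) over $s$, using (2) and $\int_0^t(s(t-s))^{-1/2}ds=\pi$. We obtain
$$\langle P_tu,u\rangle\le(\pi\sqrt2+1)\,\|u\|\sqrt{t\bar q}.$$
Finally, $\|u-P_tu\|\le\sqrt{t\bar q}$ by (H5) and Lemma 3.2(b). Thus $\|u\|^2\le(\pi\sqrt2+2)^2\,t\bar q\le43\,t\bar q$. ∎

**3.4.** Let $S_j\subset S_n$ permute the first $j$ letters, and write $\ell_j$ and $I_j$ for the quantities attached to $S_{j-1}\subset S_j$. By Theorem 3.3, additivity, and Lemma 3.2(a), for every $t$ we have
$$\sum_{j=2}^n\operatorname{Var}_{\mathbb P_t}\ell_j\le23N.\tag{3}$$

## 4. The dimension bounds the total information

**4.1. Setup.** Suppose Theorem 1.2 is false. As $A_n$ contains $S_{n-2}$, there are then $\theta<1$ and a sequence of manifolds as in §1.7 with
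$$n\to\infty,\qquad N\le\theta n.$$
We work along this sequence. All constants below are independent of $n$.

A **triple** is a three-element set $\alpha$ of letters. Let $C_\alpha$ be the group generated by a $3$-cycle on $\alpha$, and let $I_\alpha=I_{1,C_\alpha}$. The mean $\bar I_\alpha(t)$ does not depend on $\alpha$. It tends to $0$ as $t\to\infty$. It tends to $\log3$ as $t\to0$, because a finite group of isometries acts freely almost everywhere. We rescale the metric so that
$$\bar I_\alpha(1)=\tfrac1{200}.$$

**4.2. Lemma. —** *For $T\ge1$, we have $\bar I_\alpha(T)\le T^{-1/810}$.*

*Proof.* Let $t\ge1$ and $\rho=p_t/p_t^{C_\alpha}\in(0,3]$. Since $\log\rho\le\rho-1$,
$$I_\alpha\le\int(\rho-1)^2\,p_t^{C_\alpha}\,dy.\tag{4}$$
The three values of $\rho-1$ on a $C_\alpha$-orbit sum to zero, so the sum of their squares is at most $3$ times the sum of the squares of the positive ones. Moreover, $(\rho-1)^2\le3\rho\log^2\rho$ for $1\le\rho\le3$. Hence
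$$\bar I_\alpha\le9\int\ell^2\,d\mathbb P_t=9\operatorname{Var}\ell+9\bar I_\alpha^2.$$
As $\bar I_\alpha\le\frac1{18}$, Theorem 3.3 gives $\bar I_\alpha\le-810\,t\,\bar I_\alpha'$. Integrate from $1$ to $T$. ∎

**4.3. Proposition. —** *For $t\le1$, we have $\bar I_{1,S_n}(t)\le8n+\frac N2\log\frac1t$.*

*Proof.* By Lemma 3.2(a), it suffices to treat $t=1$. For $j\ge3$, every coset of $S_{j-1}$ in $S_j$ contains the identity or a $3$-cycle. So, with $\sigma$ any $3$-cycle, the triangle inequality and Pinsker's inequality give
$$\int|1-e^{-\ell_j}|\,d\mathbb P_1=\iint\big|p_1^{S_{j-1}}-p_1^{S_j}\big|\le\iint|p_1(z,y)-p_1(z,\sigma y)|\le2\sqrt{2\bar I_\alpha(1)}=\tfrac15.$$
Thus $\ell_j\le\log2$ with probability at least $\frac12$. (This is automatic for $j=2$.) By Chebyshev's inequality, $\bar I_j\le\log2+\sqrt{2\operatorname{Var}\ell_j}$. Summing and using (3), we get $\bar I_{1,S_n}(1)\le n\log2+\sqrt{46Nn}\le8n$. ∎

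## 5. Many $3$-cycles nearly fix a typical point

In §2.2, a positive proportion of the triples of particles are very close together. The same is true in general.

**5.1. Proposition. —** *For all $t_0,\varepsilon,\eta>0$ there is $\gamma>0$ such that the following holds for $n$ large. For all $z$ outside a set of volume at most $\eta$, a proportion at least $\gamma$ of the triples satisfy $I_\alpha(t_0,z)\le\varepsilon$.*

The proof rests on a fact familiar from the work of Vershik–Kerov [VK]: representations of $S_n$ of merely exponential dimension have a long row or column.

**5.2. Lemma. —** *Fix $t$ and $z$. Let $\psi=\sqrt{p_t(z,\cdot)}$ and $B=n+I_{1,S_n}(t,z)$. The average of $\langle\psi,\psi\circ\sigma\rangle$ over all $3$-cycles $\sigma$ is at least $e^{-1000B/n}-O(1/n)$, with an absolute implied constant.*

*Proof.* We first approximate the unit vector $\psi$ using an operator of controlled Hilbert–Schmidt norm. Let
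$$R(y)=\log\frac{p_{t/2}(y,y)}{p_t^{S_n}(z,y)}=\log\frac{p_{t/2}(y,y)}{p_t(z,y)}+\ell_{1,S_n}(z,y).$$
By (H3), the positive part of the first summand has $\mu_t^z$-mean at most $2N$. The positive part of the second has mean at most $I_{1,S_n}+1$, since $\int e^{-\ell}d\mu_t^z=1$. Hence the $S_n$-invariant set $\Omega=\{R\le300B\}$ has $\mu_t^z(\Omega)\ge0.99$. That is, $\|\psi-1_\Omega\psi\|\le0.1$.

Let $\Pi$ be the projection onto the eigenspaces of $-\Delta$ with eigenvalue at most $13N/t$. By (H3), $\|\nabla\psi\|^2\le N/(8t)$, so $\|\psi-\Pi\psi\|\le0.1$. The operator $A=\Pi1_\Omega$ therefore commutes with $S_n$, satisfies $\|\psi-A\psi\|\le0.2$, and has
$$\|A\|_{HS}^2=\int_\Omega\Pi(y,y)\,dy\le e^{13N/2}\int_\Omega p_{t/2}(y,y)\,dy\le e^{307B}.$$

Let $\psi'$ be the component of $\psi$ in the irreducible representations of dimension at least $D=e^{310B}$. Average the rank one operator $\langle\cdot,\psi'\rangle\psi'$ over $S_n$. The result $E$ is positive semidefinite with trace at most $1$, and its nonzero eigenvalues have multiplicity at least $D$. So these eigenvalues are at most $1/D$, and
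$$\|A\psi'\|^2=\operatorname{Tr}(A^*AE)\le e^{-3B}\le0.01.$$
Since $\|\psi'-A\psi'\|\le0.2$, we get $\|\psi'\|\le0.3$. Thus at least $0.9$ of the squared norm of $\psi$ lies in representations of dimension less than $D$.

Now let $\lambda$ be a partition of $n$, and let $a$ be the larger of the lengths of its first row and first column. The sum of all $3$-cycles acts on the corresponding representation by $\sum c^2-\binom n2$, where $c$ runs over the contents of the boxes of $\lambda$ [Ju]. So their average acts by a scalar that is at least $(a/n)^3-O(1/n)$.

All hook lengths are at most $2a$, so the dimension is at least $(n/2ea)^n$. If the dimension is less than $D$, then $a/n\ge e^{-312B/n}$. The lemma follows. ∎

**5.3. Proof of Proposition 5.1.** Let $t\le\min(1,t_0/2)$, to be chosen. By Proposition 4.3, outside a set of volume $\eta$ we have $B/n\le(9+\log\frac1t)/\eta$. Put
$$\gamma=\tfrac14\exp\!\big(-1000(9+\log\tfrac1t)/\eta\big).$$
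For such $z$ and $n$ large, Lemma 5.2 shows that a proportion at least $\gamma$ of the $3$-cycles satisfy $\langle\psi,\psi\circ\sigma\rangle\ge\gamma$. Fix one, with support $\alpha$, and let $z'=\sigma^{-1}z$.

Suppose $f$ is $L$-Lipschitz and $|P_tf(z)-P_tf(z')|=2\delta$. Split $M$ according to whether $f$ is above or below the midpoint of these two values. Cauchy–Schwarz and (H2) give
$$\gamma\le\int\sqrt{p_t(z,y)\,p_t(z',y)}\,dy\le2e^{-\delta^2/(8L^2t)}.$$
Apply this to $f=P_{t_0-t}g$ with $|g|\le1$, for which (H1) allows $L=t_0^{-1/2}$. We find
$$\int|p_{t_0}(z,y)-p_{t_0}(z',y)|\,dy\le2\sqrt{8t\log(2/\gamma)/t_0}.$$
By (4) and $|\rho-1|\le2$, the quantity $I_\alpha(t_0,z)$ is at most twice the left side. The right side tends to $0$ with $t$, so a small enough $t$ works. ∎

**5.4.** Let $U$ be a set of at least $n-3\sqrt n$ letters. A family of functions $(f_\alpha)$, indexed by the triples in $U$, is **equivariant** if $f_{g\alpha}(gz)=f_\alpha(z)$ for all permutations $g$ of $U$.

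**5.5. Corollary. —** *For all $t_0,b>0$ there is $c>0$ such that the following holds for $n$ large. If $(f_\alpha)$ is equivariant, $0\le f_\alpha\le I_\alpha(t_0,\cdot)$, and $\bar f_\alpha\ge b$, then $\|f_\alpha-f_\beta\|\ge c$ whenever $|\alpha\cap\beta|=2$.*

*Proof.* Apply Proposition 5.1 with $\varepsilon=\eta=b/4$. Outside the exceptional set, $f_\beta(z)\le\varepsilon$ for a proportion at least $\gamma/2$ of the triples in $U$. Choose $z,\alpha,\beta$ independently and uniformly. Since $f_\alpha\le2$, the mean of $(f_\alpha(z)-f_\beta(z))_+$ is at least $\frac\gamma2(b-\varepsilon-2\eta)=\gamma b/8$.

Any two triples are joined by at most three changes of a single letter, and by equivariance all such changes have the same norm. So $c=\gamma b/24$ works. ∎

## 6. Each letter has a direction of its own

We now construct the substitutes for coordinates. We want the information of disjoint triples to be nearly additive. This becomes true after we first divide by a suitable number of other triples, as in Montanari's pinning argument [Mo].

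**6.1. Lemma. —** *There are $t_0,b>0$ such that the following holds for $n$ large. If $K$ fixes the letters $1,\dots,5$ and $t\le2t_0$, then $\bar I_{K,KC_{345}}(t)\ge b$.*

*Proof.* The functions $f_\alpha=2\int_{1/2}^1I_\alpha\,dt$ are equivariant, have mean at least $\frac1{200}$, and are at most $I_\alpha(\frac12,\cdot)$. They are $2$-Lipschitz by Lemma 3.2(b). By Corollary 5.5, $F=f_{123}-f_{124}$ has $\|F\|\ge c_1$ for a constant $c_1>0$.

Put $t_0=c_1^2/128$. For $t\le2t_0$, (H5) gives $\|P_tF\|\ge c_1-4\sqrt t\ge c_1/2$. But $F$ is $K$-invariant, is bounded by $2$, and has average zero under $C_{345}$. So Lemma 3.2(d) gives the result with $b=c_1^2/32$. ∎

**6.2. The construction.** With this $t_0$, put
$$X_{K,H}=\frac1{t_0}\int_{t_0}^{2t_0}I_{K,H}\,dt,\qquad L=\sqrt{\frac{\log3}{t_0}}.$$
By Lemma 3.2(b),
$$|\nabla X_{K,H}|^2\le\frac{\log[H:K]}{t_0}.\tag{5}$$

Let $K_r$ be generated by $r$ disjoint $3$-cycles on the last $3r$ letters. Let $b_r\in[0,\log3]$ be the mean of $X_{K_r,K_rC_\alpha}$, for any triple $\alpha$ among the other letters. By Lemma 3.2(c), $b_r$ is nonincreasing in $r$. So, with $k=\lfloor n^{1/4}\rfloor$, there is $r\le k^2$ such that
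$$b_r-b_{r+k}\le2/k.$$
Fix this $r$. Let $K=K_r$ and $U=\{1,\dots,n-3r\}$, and let $X_\alpha=X_{K,KC_\alpha}$ for triples $\alpha\subset U$.

This family is equivariant. It satisfies $X_\alpha\le I_\alpha(t_0,\cdot)$ by Lemma 3.2(c), and $\bar X_\alpha\ge b$ by Lemma 6.1. Corollary 5.5 gives a constant $c_2>0$ with $\|X_{123}-X_{124}\|\ge c_2$. Define $s$ by $4L\sqrt s=c_2$, and put
$$x_\alpha=P_sX_\alpha.$$
These functions are equivariant and $L$-Lipschitz, with values in $[0,2]$.

**6.3. Claim. —** *(a) The norm $\|\nabla x_\alpha\|$ is bounded below by a positive constant.*

*(b) Fix $m$. For pairwise disjoint triples $\alpha_1,\dots,\alpha_m$ in $U$, we have $|\sum_i\nabla x_{\alpha_i}|\le L\sqrt m+e$, where $e$ is a function with $\|e\|\to0$ as $n\to\infty$.*

*Proof.* (a) By (H5), $F=x_{123}-x_{124}$ has norm at least $c_2/2$. By Lemmas 3.2(d) and 4.2, there is a constant $T$ with $\|P_TF\|\le c_2/4$. Then (H5) gives $\sqrt T\,\|\nabla F\|\ge c_2/4$.

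(b) Let $H_i=KC_{\alpha_1}\cdots C_{\alpha_i}$, and let $Y=X_{K,H_m}=\sum_iX_{H_{i-1},H_i}$. The $i$th summand is at most $X_{\alpha_i}$ by Lemma 3.2(c), and has mean $b_{r+i-1}$. Thus $Z=\sum_iX_{\alpha_i}-Y$ takes values in $[0,2m]$ and, for $n$ large, has mean at most $2m/k$. Hence $\|Z\|\to0$.

Now $\sum_i\nabla x_{\alpha_i}=\nabla P_sY+\nabla P_sZ$. The first term is bounded by $L\sqrt m$, by (5) and (H1). The second tends to $0$ in $L^2$, by (H5). ∎

**6.4. Proposition. —** *After passing to a subsequence, there are $c,\eta>0$ such that for each fixed $m$ and all large $n$, the set*
$$\big\{z:\ |\nabla x_{123}-\nabla x_{12i}|(z)>c\ \text{ for }4\le i\le m+3\big\}$$
*has volume at least $\eta$.*

The point is that $c$ and $\eta$ do not depend on $m$. The proof uses exchangeable Gram arrays, as studied by Dovbysh–Sudakov [DS], although we do not need their representation theorem.

*Proof.* Regard the inner products $\nabla x_\alpha\cdot\nabla x_\beta$ as uniformly bounded random variables on $M$. Pass to a subsequence along which all their finite joint distributions converge. The limit is the Gram array of random vectors $v_\alpha$ in a Hilbert space, indexed by the triples in $\mathbb N$. Its law is invariant under injections $\mathbb N\to\mathbb N$.

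By Claim 6.3(a), $v_{123}\ne0$ with positive probability. By Claim 6.3(b), almost surely
$$|v_{\alpha_1}+\dots+v_{\alpha_m}|\le L\sqrt m\tag{6}$$
for all $m$ and all pairwise disjoint $\alpha_1,\dots,\alpha_m$.

Suppose $\inf_{i\ge4}|v_{123}-v_{12i}|=0$ almost surely. By invariance, almost surely any letter of any triple can be replaced by a letter outside any given finite set, with an arbitrarily small change in the vector. Doing this three times, and repeating, we find for any $m$ and $\delta>0$ pairwise disjoint triples $\alpha_1,\dots,\alpha_m$ with $|v_{\alpha_i}-v_{123}|\le\delta$. Then (6) gives $|v_{123}|\le\delta+L/\sqrt m$. So $v_{123}=0$ almost surely, a contradiction.

Hence for some $c,\eta>0$ the infimum exceeds $c$ with probability greater than $\eta$. For fixed $m$ the condition in the proposition is open, so the statement follows from weak convergence. ∎

## 7. Each cover in the tower contributes one dimension

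**7.1. Proposition. —** *There is a constant $C$ such that the following holds for each sufficiently small $t>0$ and all large $n$ in the subsequence. If $1/t\le j\le n-4\sqrt n$, then*
$$\mathbb P_t\{\ell_j>\Lambda(t)\}\ge\eta/4,\qquad\text{where }\ \Lambda(t)=\tfrac12\log\tfrac1t-\tfrac12\log\log\tfrac1t-C.$$

*Proof.* We exhibit an event that is likely for $p_t^{S_{j-1}}$ and unlikely for $p_t^{S_j}$.

Let $m=\lceil1/t\rceil$. Let $a,a'$ be the last two letters of $U$, and let $J$ consist of the $m$ letters before them. For $n$ large, $S_j$ fixes all of these. For $i\le j$ or $i\in J$, write $x_i=x_{aa'i}$. For $i\le j$, put
$$G_i=\big\{|\nabla x_i-\nabla x_{i'}|>c\ \text{ for all }i'\in J\big\}\subset M.$$
By Proposition 6.4 and equivariance, $\operatorname{vol}G_i\ge\eta$. Let $\varepsilon=2L\sqrt{t\log(1/t)}$. By (H2),
$$\mathbb P_t\{|x_j(y)-x_j(z)|>\varepsilon\}\le2t.\tag{7}$$

Fix $i<j$, and let $F=x_i-x_j$. We claim that
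$$\operatorname{vol}\big(G_i\cap\{|F|\le2\varepsilon\}\big)\le\frac1{m+1}+\frac{4\varepsilon}{c^2s}.\tag{8}$$

Consider first the part where $|\nabla F|\le c$. There $j$ is the only index $i'\in J\cup\{j\}$ with $|\nabla x_i-\nabla x_{i'}|\le c$. The $m+1$ events of this kind are disjoint and have equal volume, which gives the first term.

For the other part we use the argument behind the Bouleau–Hirsch criterion [BH]. Let $\tilde F$ be $F$ truncated to $[-2\varepsilon,2\varepsilon]$. By (H5),
$$\int_{|F|\le2\varepsilon}|\nabla F|^2=-\int\tilde F\,\Delta F\le2\varepsilon\|\Delta F\|\le4\varepsilon/s.$$
Dividing by $c^2$ gives the second term of (8).

Now consider the event
$$\mathcal E=\big\{(z,y):\ y\in G_j,\ |x_j(y)-x_j(z)|\le\varepsilon\big\}.$$
By (7), $\mathbb P_t(\mathcal E)\ge\eta-2t\ge\eta/2$. On the other hand, equivariance, (7) and (8) give
$$\iint_{\mathcal E}p_t^{S_j}=\frac1j\sum_{i\le j}\mathbb P_t\big\{y\in G_i,\ |x_i(y)-x_j(z)|\le\varepsilon\big\}\le\frac1j+2t+\frac1{m+1}+\frac{4\varepsilon}{c^2s}.$$
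The right side is $O\big(\sqrt{t\log(1/t)}\big)$, so it is at most $\frac\eta4e^{-\Lambda(t)}$ for a suitable constant $C$.

Both $\mathcal E$ and $\ell_j$ are $S_{j-1}$-invariant in $y$. So their probabilities may be computed with the density $p_t^{S_{j-1}}=e^{\ell_j}p_t^{S_j}$, and
$$\mathbb P_t\big(\mathcal E\cap\{\ell_j\le\Lambda(t)\}\big)\le e^{\Lambda(t)}\iint_{\mathcal E}p_t^{S_j}\le\eta/4.$$
The rest of $\mathcal E$ has probability at least $\eta/4$. ∎

**7.2. Completing the proof of Theorem 1.2.** Fix a small $t$. For $j$ in the range of Proposition 7.1, Chebyshev's inequality gives
$$\bar I_j(t)\ge\Lambda(t)-2\sqrt{\operatorname{Var}\ell_j/\eta}.$$
The remaining $\bar I_j$ are nonnegative. Summing, and using (3) and Proposition 4.3,
$$(n-o(n))\,\Lambda(t)-2n\sqrt{23/\eta}\ \le\ \bar I_{1,S_n}(t)\ \le\ 8n+\frac{\theta n}2\log\frac1t.$$
Divide by $n$ and let $n\to\infty$ along the subsequence. We obtain
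$$\frac{1-\theta}2\log\frac1t\le\frac12\log\log\frac1t+C+8+2\sqrt{23/\eta}.$$
As $C$ and $\eta$ do not depend on $t$, and $\theta<1$, this fails for small $t$. So the sequence of §4.1 does not exist. Together with §2.1, this proves the theorem. ∎

## References

[AT] L. Ambrosio and D. Trevisan, *Well-posedness of Lagrangian flows and continuity equations in metric measure spaces*, Anal. PDE 7 (2014).

[BGL] D. Bakry, I. Gentil and M. Ledoux, *Analysis and Geometry of Markov Diffusion Operators*, Springer, 2014.

[BH] N. Bouleau and F. Hirsch, *Dirichlet Forms and Analysis on Wiener Space*, de Gruyter, 1991.

[BGT] E. Breuillard, B. Green and T. Tao, *The structure of approximate groups*, Publ. Math. IHÉS 116 (2012).

[Co] M. Collins, *On Jordan's theorem for complex linear groups*, J. Group Theory 10 (2007).

[Da] E. B. Davies, *Heat Kernels and Spectral Theory*, Cambridge Univ. Press, 1989.

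[DT] C. De Lellis and P. Topping, *Almost-Schur lemma*, Calc. Var. PDE 43 (2012).

[DS] L. Dovbysh and V. Sudakov, *Gram–de Finetti matrices*, Zap. Nauchn. Sem. LOMI 119 (1982).

[EJM] L. Esser, L. Ji and J. Moraga, *Symmetries of Fano varieties*, J. Reine Angew. Math. (2025).

[Gr] M. Gromov, *Curvature, diameter and Betti numbers*, Comment. Math. Helv. 56 (1981).

[HLX] X.-D. Hou, K. H. Leung and Q. Xiang, *A generalization of an addition theorem of Kneser*, J. Number Theory 97 (2002).

[Ju] A.-A. Jucys, *Symmetric polynomials and the center of the symmetric group ring*, Rep. Math. Phys. 5 (1974).

[KW] V. Kapovitch and B. Wilking, *Structure of fundamental groups of manifolds with Ricci curvature bounded below*, arXiv:1105.5955.

[LY] P. Li and S.-T. Yau, *On the parabolic kernel of the Schrödinger operator*, Acta Math. 156 (1986).

[MS] L. N. Mann and J. C. Su, *Actions of elementary $p$-groups on manifolds*, Trans. Amer. Math. Soc. 106 (1963).

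[Mo] A. Montanari, *Estimating random variables from random sparse observations*, Eur. Trans. Telecommun. 19 (2008).

[SY] J.-P. Sha and D. Yang, *Examples of manifolds of positive Ricci curvature*, J. Differential Geom. 29 (1989).

[VK] A. Vershik and S. Kerov, *Asymptotic theory of characters of the symmetric group*, Funct. Anal. Appl. 15 (1981).
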